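\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Id}{\mathrm{Id}}

\title{Tail entropy, analytic regularity and admissible words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The tail entropy at scale $\ep$ is the entropy carried by orbits that stay $\ep$-close to each other. We prove that it is $O(1/\log(1/\ep))$ for real analytic maps in any dimension. This order is optimal, and it removes the factor $\log\log(1/\ep)$ from the bound conjectured by Yomdin and proved by Binyamini and Novikov. We then obtain the same rate on compact invariant sets of analytic maps of Banach spaces with quasi-compact derivative. As a consequence, the two-dimensional Navier--Stokes equations have a measure of maximal entropy. Both results come from a covering estimate for the zeros of holomorphic maps in many variables, whose proof uses no semialgebraic geometry.
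\end{abstract}

\maketitle

\section{Introduction}

Tail entropy goes back to R. Bowen \cite{Bowen} and M. Misiurewicz \cite{Mis}. For a map $T$ and a scale $\ep$, the number $h^*(T,\ep)$ bounds the entropy that is missed when orbits are observed with precision $\ep$. If it tends to zero with $\ep$, then the measure-theoretic entropy is upper semicontinuous and attains its maximum. This is the case for $C^\infty$ maps of compact manifolds, by the work of Yomdin \cite{Y87}, Newhouse \cite{New} and Buzzi \cite{Buzzi}, but the convergence may be arbitrarily slow \cite{BLY}. In this article we determine its order for analytic maps.

\smallskip

The problem originates in Yomdin's paper \cite{Y91} of 1991. The best general upper bound, due to Binyamini and Novikov \cite{BN}, has order $\log\log(1/\ep)/\log(1/\ep)$, while the known analytic examples only reach $1/\log(1/\ep)$. As far as we know, this gap has remained open even for surface diffeomorphisms. We show that the second order is the right one (see Subsection~\ref{ss:manifolds} and Theorem~\ref{thm:manifold}). The argument also works in infinite dimension, where it yields measures of maximal entropy for dissipative evolution equations (see Subsection~\ref{ss:banach} and Theorem~\ref{thm:banach}).

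\smallskip

We take the viewpoint of admissible words from the approach of Baraviera, Carvalho and Pessil \cite{BCP} to the metric mean dimension of H\"older maps. They regard orbits as the admissible words of the subshift defined by the graph of the map, measure the set of words by the volume of a thickening, and let the regularity of the map tie the scale $\ep$ to a larger scale $\ep^\alpha$. Two scales also appear in our argument, inside one dynamical ball. There the admissible words of a suitable iterate have size $\ep$, and they solve equations which are holomorphic up to size $\ep^{1/2}$. Counting the successors of each letter, as is done in \cite{BCP}, would only return the Lipschitz bound for the entropy. Instead, we use the distance between the two scales to count whole words at once (see Subsection~\ref{ss:covering} and Theorem~\ref{thm:covering}).

\smallskip

The rest of the introduction contains the statements and some examples. Section~\ref{s:prelim} gathers the definitions, Sections~\ref{s:zeros} to~\ref{s:banach} give the proofs, and Section~\ref{s:questions} lists three questions.

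\subsection{Analytic maps of manifolds}\label{ss:manifolds}

Let $M$ be a real analytic manifold with a Riemannian metric, let $T\colon M\to M$ be a smooth map, and let $X\subset M$ be a compact set with $T(X)\subset X$. All entropies refer to the restriction of $T$ to $X$. Put
$$R(T)\,=\,\lim_{n\to+\infty}\frac1n\,\log^+\max_{x\in X}\|DT^n(x)\|.$$
When $X=M$ and $T$ is real analytic, it is known that, for small $\ep$,
\begin{equation}\label{eq:BN}
\max\big\{h^*(T,\ep),\,v^*(T,\ep)\big\}\,\leq\,C(T)\,\frac{\log\log(1/\ep)}{\log(1/\ep)},
\end{equation}
where $v^*(T,\ep)$ is the local volume growth of analytic discs. Yomdin \cite{Y91} proved the volume estimate for curves on surfaces and conjectured it in all dimensions. Liao \cite{Liao} found a rate for the tail entropy which is common to all analytic maps of a given manifold. Burguet, Liao and Yang \cite{BLY} reduced \eqref{eq:BN} to polynomial bounds in the Yomdin--Gromov algebraic lemma, and these bounds were established in \cite{BN}. The paper \cite{BLY} also contains an upper bound of order $1/\log(1/\ep)$ for multimodal interval maps, and examples with a lower bound of that order.

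\begin{maintheorem}\label{thm:manifold}
If $T\colon M\to M$ is real analytic and $X\subset M$ is a compact set with $T(X)\subset X$, then
$$\limsup_{\ep\to0^+}\ \log(1/\ep)\,h^*(T,\ep)\,\leq\,(4\log2)\,R(T)\,\dim M.$$
If $X=M$, the same inequality holds for $v^*(T,\ep)$.
\end{maintheorem}

By the inequalities \eqref{eq:bowen} below, this controls the error made by computing the entropy at a fixed scale.

\begin{maincorollary}
In the setting of Theorem~\ref{thm:manifold} there is $C>0$ such that, for every small $\ep$, every invariant probability measure $\mu$ on $X$ and every finite Borel partition $\cP$ of diameter at most $\ep$,
$$h_{top}(T)-h_\ep(T)\,\leq\,\frac{C}{\log(1/\ep)}\qquad\text{and}\qquad h_\mu(T)-h_\mu(T,\cP)\,\leq\,\frac{C}{\log(1/\ep)}.$$
\end{maincorollary}

The next example shows that, in every dimension, the constant in Theorem~\ref{thm:manifold} cannot be improved by more than a factor $8$. Its mechanism is well known (cf.\ \cite{BLY}).

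\begin{example}[Products of quadratic maps]\label{ex:quadratic}
The homeomorphism $H(t)=\sin^2(\pi t/2)$ of $[0,1]$ is $\frac\pi2$-Lipschitz and conjugates the tent map $\tau(t)=1-|2t-1|$ to $f(x)=4x(1-x)$. For $k\geq3$, the iterate $\tau^k$ sends each half of $J=[\frac12-2^{-k},\frac12+2^{-k}]$ affinely onto $[0,1]$. The points which stay in $J$ under $\tau^k$ thus form a Cantor set $C_k$, on which $\tau^k$ is a full shift on two symbols. The maps $\tau^i$, $0\leq i<k$, are affine on $\tau(J)$ with slope $\pm2^i$, and $\tau^k(C_k)\subset J$. Hence every iterate of $C_k$ has diameter at most $2^{1-k}$.

Let $T=f\times\cdots\times f$ act on $X=[0,1]^D\subset\RR^D$, so that $R(T)=\log4$. The set $H(C_k)^D$ has entropy $(D\log2)/k$, and all its iterates have diameter at most $\pi\sqrt D\,2^{-k}$. Therefore
$$\liminf_{\ep\to0^+}\ \log(1/\ep)\,h^*(T,\ep)\,\geq\,D(\log2)^2\,=\,\frac{\log2}{2}\,R(T)\,D.$$
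Since $f$ extends analytically to the projective line, the order $1/\log(1/\ep)$ also occurs on a closed manifold of each dimension.
\end{example}

\subsection{Analytic maps of Banach spaces}\label{ss:banach}

Much of smooth ergodic theory has been extended to maps of Hilbert or Banach spaces whose derivative is compact up to a contraction. Compact invariant sets have finite dimension \cite{MP,Mane}, and there are versions of Ruelle's inequality \cite{Thi}, of Katok's horseshoes \cite{LY} and of the entropy formula for SRB measures \cite{BY}. We know of no counterpart of Newhouse's theorem in this setting. Recent progress on the entropy at small scales, such as the construction of symbolic extensions for $C^{1,\alpha}$ maps by Luo and Yang \cite{LuoYang}, concerns compact manifolds. Such results do not transfer directly, because an invariant set of finite dimension need not lie in a smooth finite-dimensional manifold.

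\begin{maintheorem}\label{thm:banach}
Let $U$ be an open subset of a real Banach space $E$, let $T\colon U\to E$ be real analytic, and let $X\subset U$ be a nonempty compact set with $T(X)=X$. Assume that there is $q\geq1$ such that, for every $x\in X$, the derivative $DT^q(x)$ is the sum of a compact operator and an operator of norm less than $1$. Then there is $C>0$ such that, for every small $\ep$,
$$h^*(T,\ep)\,\leq\,\frac{C}{\log(1/\ep)}.$$
\end{maintheorem}

No injectivity, hyperbolicity or spectral gap is assumed. The facts recalled in Subsection~\ref{ss:tail} give the following consequence.

\begin{maincorollary}\label{cor:mme}
In the setting of Theorem~\ref{thm:banach}, the function $\mu\mapsto h_\mu(T)$ is finite and upper semicontinuous on the invariant probability measures of $X$. Every continuous potential has an equilibrium state, and in particular there is a measure of maximal entropy.
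\end{maincorollary}

In the two examples below, $T$ is the time-one map of a semiflow $(T_t)_{t\geq0}$. If $\mu$ has maximal entropy for $T$, then $\int_0^1(T_t)_*\mu\,dt$ has the same entropy and is invariant under the semiflow.

\begin{example}[Navier--Stokes equations]
Consider the incompressible Navier--Stokes equations on a smooth bounded planar domain, with no-slip boundary conditions, any positive viscosity and any time-independent force in $L^2$. Let $A$ be the Stokes operator. The global attractor $X$ is compact in $L^2$ and bounded in the domain $\mathcal D(A)$ (cf.\ \cite{CF}), so it is compact in $E=\mathcal D(A^{3/4})$. As $E$ embeds in $L^\infty\cap H^1$, the nonlinear term is a bounded quadratic map from $E$ to $L^2$.

Solutions of a semilinear parabolic equation whose nonlinearity is analytic from $\mathcal D(A^\alpha)$ to the base space, $\alpha<1$, depend analytically on the initial value in $\mathcal D(A^\alpha)$ (cf.\ \cite[Section~3.4]{Henry}). Thus $T$ is analytic on $E$. By variation of constants, $T$ sends a neighbourhood of each point to a bounded subset of $\mathcal D(A^{7/8})$, so its derivative is compact. By Corollary~\ref{cor:mme}, the attractor carries a measure of maximal entropy.
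\end{example}

\begin{example}[Delay equations]
Let $a>0$ and let $g\colon\RR\to\RR$ be bounded and real analytic. The time-one map of $x'(t)=-ax(t)+g(x(t-1))$ on $E=C([-1,0])$ is
$$(T\varphi)(s)\,=\,e^{-a(s+1)}\varphi(0)+\int_{-1}^se^{-a(s-u)}g(\varphi(u))\,du.$$
It is analytic, and its derivative is compact by the Arzel\`a--Ascoli theorem. So Corollary~\ref{cor:mme} applies to the global attractor. This includes the Mackey--Glass equation, where $g(x)=bx/(1+x^{10})$.
\end{example}

\subsection{A covering estimate}\label{ss:covering}

Both theorems are deduced from a statement with no dynamics in it. We endow $\CC^N$ with the maximum norm $|\cdot|$, matrices with the induced operator norm, and write $\Delta^N_\rho=\{z\in\CC^N:|z|<\rho\}$. For $K\geq1$ and $\rho>4$, set
\begin{equation}\label{eq:kappa}
\kappa\,=\,\kappa(K,\rho)\,=\,\frac{\log(4K)}{\log(\rho/4)}.
\end{equation}

\begin{maintheorem}\label{thm:covering}
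Given $K\geq1$, $\rho>4$ and $L,s,\delta,\gamma>0$, the following holds for all large enough $N$. Let $\cF$ be a family of holomorphic maps $\Delta^N_\rho\to\CC^N$ such that
\begin{itemize}
\item[(F1)] $\|DF(z)\|\leq K$ for every $F\in\cF$ and $z\in\Delta^N_\rho$;
\item[(F2)] for every $\eta\in(0,1)$, the family $\cF$ is covered by at most $L\eta^{-s}$ sets of diameter at most $\eta$ in the supremum norm.
\end{itemize}
Then every $\delta$-separated subset of
$$Z(\cF)\,=\,\big\{z:\ |z|\leq1,\ \ F(z)=0\text{ and }|\det DF(z)|\geq1\text{ for some }F\in\cF\big\}$$
has at most $e^{\gamma N}\,2^{(1+\kappa)N}$ elements.
\end{maintheorem}

The exponential rate depends neither on the resolution $\delta$ nor on the size of the family. Moreover, it stays bounded when $K$ grows like a power of $\rho$. This last feature is what eliminates the double logarithm in \eqref{eq:BN}.

\section{Preliminaries}\label{s:prelim}

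\subsection{Tail entropy and local volume growth}\label{ss:tail}

Let $T$ be a continuous map of a compact metric space $(X,d)$. Write $d_n(x,y)=\max_{0\leq i<n}d(T^ix,T^iy)$ and
$$B_n(x,\ep)\,=\,\{y\in X:\ d_n(x,y)\leq\ep\}.$$
For $Y\subset X$, let $S(Y,d,\delta)$ be the least number of sets of diameter at most $\delta$ that cover $Y$. Let $S_1(Y,d,\delta)$ be the largest cardinality of a $\delta$-separated subset of $Y$, that is, one whose distinct points are at distance at least $\delta$. The entropy at scale $\ep$ is $h_\ep(T)=\lim_n\frac1n\log S(X,d_n,\ep)$, and it converges to $h_{top}(T)$ as $\ep\to0^+$. The space $X$ has \emph{finite box dimension} if $S(X,d,\eta)\leq L\eta^{-s}$ for some $L,s>0$ and all $\eta\in(0,1)$.

\begin{definition}
The \emph{tail entropy of $T$ at scale $\ep$} is
$$h^*(T,\ep)\,=\,\lim_{\delta\to0^+}\ \limsup_{n\to+\infty}\ \frac1n\,\log\,\sup_{x\in X}S_1\big(B_n(x,\ep),d_n,\delta\big).$$
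\end{definition}

It bounds from above the entropy of each set $\bigcap_nB_n(x,\ep)$, which is the quantity used in \cite{Bowen}. If $X$ is finite-dimensional, $\mu$ is an invariant probability measure and $\cP$ is a finite Borel partition of diameter at most $\ep$, then (cf.\ \cite{Bowen})
\begin{equation}\label{eq:bowen}
h_{top}(T)\,\leq\,h_\ep(T)+h^*(T,\ep)\qquad\text{and}\qquad h_\mu(T)\,\leq\,h_\mu(T,\cP)+h^*(T,\ep).
\end{equation}
On any compact metric space, if $h^*(T,\ep)\to0$ as $\ep\to0^+$, then $h_{top}(T)$ is finite and $\mu\mapsto h_\mu(T)$ is upper semicontinuous (cf.\ \cite{Mis}).

\begin{definition}
The \emph{local volume growth} of a smooth map $T$ of a compact analytic manifold $M$ is
$$v^*(T,\ep)\,=\,\sup_\sigma\ \limsup_{n\to+\infty}\ \frac1n\,\log\,\sup_{x\in M}\int_{\sigma^{-1}(B_n(x,\ep))}\big\|\wedge^\ell D(T^{n-1}\circ\sigma)(t)\big\|\,dt.$$
The first supremum runs over $1\leq\ell\leq\dim M$ and all maps $\sigma\colon[0,1]^\ell\to M$ which are analytic on a neighbourhood of the cube.
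\end{definition}

\subsection{Holomorphic maps}\label{ss:holomorphic}

The norm of a matrix is the largest sum of the moduli of the entries in a row. Hence it does not increase when we pass to a submatrix, and $|\det A|\leq\|A\|^N$ for a square matrix of order $N$. If $F,G\colon\Delta_\rho^N\to\CC^N$ are holomorphic, $\rho>4$ and $\|DF\|\leq K$, then Cauchy's estimate along complex lines gives, for $|z|,|z'|\leq2$,
\begin{equation}\label{eq:cauchy}
\|DF(z)-DF(z')\|\leq K|z-z'|\qquad\text{and}\qquad\|DF(z)-DG(z)\|\leq\sup_{\Delta^N_\rho}|F-G|.
\end{equation}

We complexify a real Banach space with the norm $\|x+iy\|=\sup_t\|x\cos t-y\sin t\|$, for which real vectors, functionals and operators keep their norms. A map is \emph{real analytic} if, near each point, it is the restriction of a holomorphic map between the complexifications.

\section{Zeros of holomorphic maps}\label{s:zeros}

\subsection{Counting nondegenerate zeros}

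The function $B$ in the next proof is the classical Bezoutian (cf.\ \cite{SS}). We combine it with a dimension count of the kind used for two-distance sets \cite{LRS} and with Taylor approximation, as in the determinant method of Bombieri and Pila \cite{BP}.

\begin{lemma}\label{lem:count}
Let $K\geq1$, $\rho>4$ and $N\geq1$. A holomorphic map $F\colon\Delta^N_\rho\to\CC^N$ with $\|DF\|\leq K$ has at most $2^{(1+\kappa)N+1}$ zeros $z$ such that $|z|\leq2$ and $|\det DF(z)|\geq2^{-N}$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of these zeros. For $x\in Z$ and $y\in\Delta^N_\rho$, define
$$H(x,y)\,=\,\int_0^1DF\big(x+t(y-x)\big)\,dt\qquad\text{and}\qquad B(x,y)\,=\,\det H(x,y).$$
Since $H(x,y)(y-x)=F(y)-F(x)$, we have
\begin{equation}\label{eq:diagonal}
B(x,y)=0\quad\text{for distinct }x,y\in Z,\qquad\quad|B(x,x)|\geq2^{-N}\quad\text{for }x\in Z.
\end{equation}
The function $B(x,\cdot)$ is holomorphic on $\Delta^N_\rho$ and bounded by $K^N$. By Cauchy's estimate for $\zeta\mapsto B(x,\zeta y)$, its homogeneous part of degree $i$ has modulus at most $K^N(2/\rho)^i$ when $|y|\leq2$.

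Take $k=\lceil\kappa N\rceil$, so that $(\rho/4)^k\geq(4K)^N$. Let $P_x$ be the Taylor polynomial of $B(x,\cdot)$ of degree $k$ at the origin. As $2/\rho<1/2$, for $|y|\leq2$ we get
\begin{equation}\label{eq:taylor}
|B(x,y)-P_x(y)|\,<\,K^N(2/\rho)^k\,\leq\,2^{-k}\,4^{-N}.
\end{equation}

The polynomials of degree at most $k$ in $N$ variables form a space of dimension $Q=\binom{N+k}{k}<2^{N+k}$. Suppose that $Z$ contains distinct points $x_0,\dots,x_Q$. Then there is a nontrivial relation $\sum_ic_iP_{x_i}=0$, and we may assume that $\max_i|c_i|=|c_0|=1$. Evaluating at $x_0$ and using \eqref{eq:diagonal} and \eqref{eq:taylor}, we obtain
$$2^{-N}\,\leq\,|B(x_0,x_0)|\,=\,\Big|\sum_{i=0}^Qc_i\big(B(x_i,x_0)-P_{x_i}(x_0)\big)\Big|\,<\,(Q+1)\,2^{-k}\,4^{-N}\,\leq\,2^{-N}.$$
This is impossible, so $\#Z\leq Q<2^{N+k}\leq2^{(1+\kappa)N+1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:covering}}

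The points of $Z(\cF)$ solve different equations, and we want to move many of them slightly so that they solve a common one. The difficulty is that $DF(z)^{-1}$ may be exponentially large in $N$. We overcome it by discarding a bounded number of equations, selected through minors of maximal modulus. This device is familiar from low-rank approximation (cf.\ \cite{GT}).

We may assume that $\delta\leq1$. Put $\theta=\gamma/(4s+8)$, choose an integer $j_0\geq1$ with
$$\theta\,\Big(1+\frac12+\cdots+\frac1{j_0}\Big)\,>\,\log K,$$
and let $N>j_0$. For each $z\in Z(\cF)$ fix a map $F_z\in\cF$ as in the definition of $Z(\cF)$.

\medskip

\noindent\textbf{Step 1:} Choice of a minor.

\smallskip

Given $z\in Z(\cF)$, let $\mu_j$ be the largest modulus of a minor of order $N-j$ of $DF_z(z)$. Then $\mu_0\geq1$ and $\mu_j\leq K^N$. There is $0\leq j<j_0$ such that
$$\mu_{j+1}\,\leq\,e^{\theta N/(j+1)}\,\mu_j,$$
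since otherwise $\mu_{j_0}>K^N$. Take the least such $j$, so that $\mu_j\geq\mu_0\geq1$. Choose sets $I$ of rows and $J$ of columns, each with $N-j$ elements, for which the corresponding submatrix $A$ satisfies $|\det A|=\mu_j$. By Cramer's rule, the entries of $A^{-1}$ have modulus at most $\mu_{j+1}/\mu_j$. Thus
\begin{equation}\label{eq:minor}
|\det A|\geq1\qquad\text{and}\qquad\|A^{-1}\|\,\leq\,\beta_j:=Ne^{\theta N/(j+1)}.
\end{equation}
We call $(j,I,J)$ the \emph{type} of $z$. We write points of $\CC^N$ as $(u,v)$, where $u\in\CC^{N-j}$ collects the coordinates in $J$ and $v\in\CC^j$ the others. In particular, $z=(u_z,v_z)$. Given $G\in\cF$, we denote by $G_I$ its components with index in $I$.

\medskip

\noindent\textbf{Step 2:} Moving the zero.

\smallskip

Set $b_j=\delta/(4K\beta_j)$ and $\eta_j=b_j/(4K\beta_j)$. Let $G\in\cF$ and $v\in\CC^j$ satisfy $\sup|G-F_z|\leq\eta_j$ and $|v-v_z|\leq\eta_j$. We claim that there is $u$ with
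\begin{equation}\label{eq:moved}
|u-u_z|\leq b_j,\qquad G_I(u,v)=0,\qquad|\det D_uG_I(u,v)|\geq2^{-(N-j)}.
\end{equation}
Consider $\Phi(u)=u-A^{-1}G_I(u,v)$ on the ball $|u-u_z|\leq b_j$. By \eqref{eq:cauchy} and \eqref{eq:minor},
\begin{align*}
\|D\Phi(u)\|\,&\leq\,\beta_j\,\|A-D_uG_I(u,v)\|\,\leq\,\beta_j(Kb_j+\eta_j)\,\leq\,1/2,\\
|\Phi(u_z)-u_z|\,&\leq\,\beta_j\,|G_I(u_z,v)|\,\leq\,\beta_j(K\eta_j+\eta_j)\,\leq\,b_j/2.
\end{align*}
So $\Phi$ is a contraction of the ball into itself, and its fixed point $u$ solves $G_I(u,v)=0$. Moreover, $D_uG_I(u,v)=A\,(\Id-D\Phi(u))$, and all eigenvalues of the second factor have modulus at least $1/2$. This proves \eqref{eq:moved}.

\medskip

\noindent\textbf{Step 3:} Comparison of volumes.

\smallskip

Let $Y\subset Z(\cF)$ be $\delta$-separated. For each $j<j_0$, fix a cover of $\cF$ given by (F2) with $\eta=\eta_j$. Sort the points $z\in Y$ first by their type $(j,I,J)$, and then by an element of the $j$-th cover that contains $F_z$. For each $j$ there are at most $N^{2j}L\eta_j^{-s}$ classes.

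Let $Y'$ be a class and let $G$ be one of the maps $F_z$ with $z\in Y'$. The polydiscs of radius $\eta_j$ centred at the points $v_z$, $z\in Y'$, lie in $\Delta^j_2$, and each fills the fraction $(\eta_j/2)^{2j}$ of its volume. Hence there is $v\in\Delta_2^j$ such that $|v-v_z|\leq\eta_j$ for at least $(\eta_j/2)^{2j}\,\#Y'$ points $z\in Y'$. If $j=0$, there is no variable $v$ and we keep all of $Y'$.

For each of these points, Step 2 provides a solution $u$ of \eqref{eq:moved}, and $|(u,v)-z|\leq b_j\leq\delta/4$. These solutions are therefore distinct and satisfy $|u|\leq2$. Lemma~\ref{lem:count}, applied to $G_I(\cdot,v)$ in $N-j$ variables, gives
$$\#Y'\,\leq\,(2/\eta_j)^{2j}\,2^{(1+\kappa)N+1}.$$
Now $1/\eta_j=16K^2\delta^{-1}N^2e^{2\theta N/(j+1)}$ and $(s+2j)/(j+1)\leq s+2$. Adding over the classes, we find
$$\#Y\,\leq\,2^{(1+\kappa)N+1}\sum_{j<j_0}L\,(2N)^{2j}\,\eta_j^{-(s+2j)}\,\leq\,CN^C\,e^{2(s+2)\theta N}\,2^{(1+\kappa)N},$$
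where $C$ depends only on $K,L,s,\delta$ and $j_0$. Since $2(s+2)\theta=\gamma/2$, the theorem follows. \qed

\section{Admissible words}\label{s:words}

As in \cite{BCP}, we identify a point $y$ with the word $(y,T^py,\dots,T^{mp}y)$, which is admissible for the transitions given by the graph of $T^p$. Each letter is determined by the previous ones. Thus, if the first letter is treated as a parameter, the equations of admissibility are triangular and have Jacobian $1$. The next proposition isolates the properties that we need.

\begin{proposition}\label{prop:words}
Let $T$ be a continuous map of a compact metric space $(X,d)$ of finite box dimension, and let $\ep>0$. Assume that there are $p,D\in\NN$, $K,C\geq1$ and $\rho>4$ with the following property. For every $x\in X$ and $m\geq1$, one can assign to each $y\in B_{mp+1}(x,\ep)$ a word $w(y)\in\CC^{mD}$ and a holomorphic map $F_y\colon\Delta^{mD}_\rho\to\CC^{mD}$ so that
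\begin{itemize}
\item[(W1)] $|w(y)|\leq1$, $F_y(w(y))=0$, $\|DF_y\|\leq K$ and $\det DF_y\equiv1$;
\item[(W2)] $\sup|F_y-F_{y'}|\leq C\,d(y,y')$;
\item[(W3)] $d(T^{ip}y,T^{ip}y')\leq C\big(d(y,y')+|w(y)-w(y')|\big)$ for $0\leq i\leq m$.
\end{itemize}
Then
$$h^*(T,\ep)\,\leq\,\frac{\big(1+\kappa(K,\rho)\big)\,D\log2}{p}.$$
\end{proposition}

\begin{proof}
Fix $\delta,\gamma>0$, and choose $\delta'>0$ such that $d(y,y')<2C\delta'$ implies $d_p(y,y')<\delta$. Given $x\in X$ and $n>p$, put $m=\lfloor(n-1)/p\rfloor$, so that $mp+1\leq n\leq(m+1)p$. By (W1), (W2) and the finiteness of the box dimension, the family $\cF=\{F_y:y\in B_n(x,\ep)\}$ satisfies (F1) and (F2) with constants independent of $x$ and $n$. All the words $w(y)$ belong to $Z(\cF)$.

If $y,y'\in B_n(x,\ep)$ and $d_n(y,y')\geq\delta$, then $d(T^{ip}y,T^{ip}y')\geq2C\delta'$ for some $0\leq i\leq m$. If moreover $d(y,y')\leq\delta'$, then (W3) gives $|w(y)-w(y')|\geq\delta'$. Applying Theorem~\ref{thm:covering} with $N=mD$ within each element of a cover of $X$ of diameter $\delta'$, we obtain, for large $n$ and every $x$,
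$$S_1\big(B_n(x,\ep),d_n,\delta\big)\,\leq\,S(X,d,\delta')\,e^{\gamma mD}\,2^{(1+\kappa)mD}.$$
It remains to let $n\to+\infty$, and then $\gamma\to0$ and $\delta\to0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:manifold}}\label{s:manifold}

Let $D=\dim M$ and fix $\la>R(T)$. By compactness of $X$, there are $r_0>0$ and $L_0\geq1$ such that each $x\in X$ has an $L_0$-bi-Lipschitz analytic chart $\varphi_x\colon(-r_0,r_0)^D\to M$, with $\varphi_x(0)=x$, whose image contains a ball of fixed radius about $x$. We obtain all of them by translation from relatively compact pieces of finitely many analytic charts.

Choose $q\geq1$ such that $L_0^2\,\|DT^q(x)\|\leq e^{\la q}/2$ on $X$. The maps $\varphi_{T^qx}^{-1}\circ T^q\circ\varphi_x$, $x\in X$, fix the origin and have uniformly bounded holomorphic extensions to a common polydisc. By Cauchy's estimate, there is $r_1>0$ such that their derivatives have norm at most $e^{\la q}$ on $\Delta^D_{r_1}$. By composition, if $p$ is a multiple of $q$ and $K_0=e^{\la p}$, then
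$$g_x\,=\,\varphi_{T^px}^{-1}\circ T^p\circ\varphi_x$$
extends holomorphically to $\Delta^D_{r_1/K_0}$, with $\|Dg_x\|\leq K_0$.

Following Yomdin \cite{Y91}, we take the iterate proportional to $\log(1/\ep)$. For small $\ep$, set
$$p\,=\,q\Big\lfloor\frac{\log(1/\ep)}{2\la q}\Big\rfloor,\qquad K\,=\,1+K_0,\qquad\rho\,=\,\frac{r_1}{K_0L_0\,\ep}.$$
Both $K$ and $\rho$ are comparable to $\ep^{-1/2}$. So $\rho>4$ for small $\ep$, the number $\kappa$ in \eqref{eq:kappa} tends to $1$, and
\begin{equation}\label{eq:limit}
\lim_{\ep\to0^+}\ \log(1/\ep)\,\frac{(1+\kappa)D\log2}{p}\,=\,(4\log2)\,\la\,D.
\end{equation}
As $\la>R(T)$ is arbitrary, it suffices to bound $h^*(T,\ep)$ and $v^*(T,\ep)$ by $(1+\kappa)D(\log2)/p$.

\subsection{Tail entropy}

Fix $x\in X$ and $m\geq1$, and write $x_i=T^{ip}x$. The rescaled maps
$$G_i(z)\,=\,\frac{g_{x_i}(L_0\ep z)}{L_0\ep}$$
are holomorphic on $\Delta^D_\rho$ and satisfy $\|DG_i\|\leq K_0$. For $a\in\Delta^D_\rho$ and $w=(w_1,\dots,w_m)\in\Delta_\rho^{mD}$, define
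$$F(a,w)\,=\,\big(w_1-G_0(a),\ w_2-G_1(w_1),\ \dots,\ w_m-G_{m-1}(w_{m-1})\big).$$
The derivative $D_wF$ is block lower triangular with identity blocks on the diagonal, and its norm is at most $K$. Given $y\in B_{mp+1}(x,\ep)$, put
$$w_i(y)\,=\,\frac{\varphi_{x_i}^{-1}(T^{ip}y)}{L_0\ep}\,\in\,[-1,1]^D\qquad(0\leq i\leq m),$$
and let $w(y)=(w_1(y),\dots,w_m(y))$ and $F_y=F(w_0(y),\cdot)$. Since $w_{i+1}(y)=G_i(w_i(y))$, condition (W1) holds. Conditions (W2) and (W3) follow from
$$\sup|F_y-F_{y'}|\,\leq\,\frac{K_0}{\ep}\,d(y,y')\qquad\text{and}\qquad d(T^{ip}y,T^{ip}y')\,\leq\,L_0^2\,\ep\,|w_i(y)-w_i(y')|.$$
Proposition~\ref{prop:words} now gives the required bound for $h^*(T,\ep)$.

\subsection{Volume growth}

Let $X=M$ and let $\sigma\colon[0,1]^\ell\to M$ be analytic near the cube. Constants in this subsection may depend on $\sigma$ and $\ep$, but not on $x$ or $n$. Put $m=\lfloor(n-1)/p\rfloor$.

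Divide $[0,1]^\ell$ into a constant number of equal cubes, and parametrize each of them affinely by $[-1,1]^\ell$. If the cubes are small enough then, on each one that meets $\sigma^{-1}(B_n(x,\ep))$, the map $\psi=(\varphi_x^{-1}\circ\sigma)/(L_0\ep)$ extends holomorphically to $\Delta^\ell_\rho$ with $\|D\psi\|\leq1/(2\rho)$. As it takes a value of norm at most $1$, its image lies in $\Delta^D_\rho$. Fix such a cube, and let $\Omega\subset[-1,1]^\ell$ be the set of parameters sent into $B_n(x,\ep)$.

The map $\Psi=G_{m-1}\circ\cdots\circ G_0\circ\psi$ is defined near $\Omega$ and sends $\Omega$ into $[-1,1]^D$. Since $0\leq n-1-mp<p$, the contribution of $\Omega$ to the integral that defines $v^*(T,\ep)$ is at most a constant times
$$\sum_{\pi}\int_\Omega|\det D(\pi\circ\Psi)(t)|\,dt,$$
where $\pi$ runs over the coordinate projections from $\CC^D$ to $\CC^\ell$. Fix $\pi$. By the area formula, the corresponding integral is at most
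$$2^\ell+\int_{[-1,1]^\ell}\#\big\{t\in\Omega:\ \pi(\Psi(t))=c,\ \ |\det D(\pi\circ\Psi)(t)|\geq1\big\}\,dc.$$
Each $t$ counted here, together with the word of $\sigma(t)$, is a zero of norm at most $1$ of
$$(t,w)\in\Delta_\rho^{\ell+mD}\ \longmapsto\ \big(F(\psi(t),w),\ \pi(w_m)-c\big)\in\CC^{mD+\ell}.$$
The derivative of this map has norm at most $K$. Since $\det D_wF=1$, the Schur complement formula shows that its Jacobian at that zero is $\pm\det D(\pi\circ\Psi)(t)$. By Lemma~\ref{lem:count}, the last integrand is at most $2^{(1+\kappa)(mD+\ell)+1}$. Hence $v^*(T,\ep)\leq(1+\kappa)D(\log2)/p$, and \eqref{eq:limit} finishes the proof. \qed

\section{Proof of Theorem~\ref{thm:banach}}\label{s:banach}

By Theorem~\ref{thm:manifold}, we may assume that $E$ has infinite dimension. We will record only $D$ coordinates of each letter and recover the others from the past, in the spirit of the determining modes of Foias and Prodi \cite{FP}. It is essential that $D$ does not grow with the iterate. Part (a) of the next lemma is due to Mallet-Paret \cite{MP} and Ma\~n\'e \cite{Mane}, and we include its short proof.

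\begin{lemma}\label{lem:modes}
Under the assumptions of Theorem~\ref{thm:banach}:
\begin{itemize}
\item[(a)] $X$ has finite box dimension.
\item[(b)] There is $D\in\NN$ such that, for every large multiple $p$ of $q$ and every $x\in X$, there are linear maps $\pi\colon E\to\RR^D$ and $\iota\colon\RR^D\to E$ with
$$\|\pi\|\leq1,\qquad\|\iota\|\leq D,\qquad\|(\Id-\iota\pi)\,DT^p(x)\|\leq1/4.$$
The same bounds hold for their complexifications.
\end{itemize}
\end{lemma}

\begin{proof}
For each $x\in X$, the image of the closed unit ball under $DT^q(x)$ is covered by finitely many balls of radius less than $1$. Slightly larger balls serve for all nearby points. By compactness, there are $\nu\in\NN$ and $\theta\in(0,1)$ such that $\nu$ balls of radius $\theta$ suffice for each $x\in X$. By the chain rule,
\begin{equation}\label{eq:balls}
DT^{kq}(x)\big(\{\|v\|\leq1\}\big)\ \text{ is covered by $\nu^k$ balls of radius $\theta^k$.}
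\end{equation}

(a) Fix $k$ with $\theta^k\leq1/8$. For all small $\eta$ and all $x\in X$, the map $T^{kq}$ differs from its affine approximation at $x$ by at most $\eta/8$ on the ball of radius $\eta$ about $x$. So the image of this ball is covered by $\nu^k$ balls of radius $\eta/4$. As $T^{kq}(X)=X$, we get $S(X,d,\eta/2)\leq\nu^k\,S(X,d,\eta)$, and (a) follows by iteration.

(b) Choose $D$ with $\nu\theta^D<1$, put $c=1/(4D+4)$ and write $A=DT^{kq}(x)$. We claim that, for large $k$, there is a subspace $V$ of dimension $D$ with $\mathrm{dist}(Av,V)\leq c$ for every unit vector $v$. Otherwise we can choose, one after another, unit vectors $v_1,\dots,v_D$ such that
$$\mathrm{dist}\big(Av_i,\ \mathrm{span}(Av_1,\dots,Av_{i-1})\big)\,>\,c.$$
Consider the points $\sum_it_iAv_i$, where each $t_i\in[0,1/D]$ is an integer multiple of $2\theta^k/c$. They lie in the image of the unit ball. Looking at the last index at which two of them differ, we see that their mutual distances exceed $2\theta^k$. By \eqref{eq:balls},
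$$\big(c/(2D)\big)^D\,\theta^{-kD}\,\leq\,\nu^k.$$
This fails for all $k$ beyond a bound independent of $x$, which proves the claim.

By Auerbach's lemma and the Hahn--Banach theorem, $V$ has a basis of unit vectors $e_1,\dots,e_D$ whose dual functionals extend to functionals $e_i^*$ of norm $1$ on $E$. Set $\pi(v)=(e_i^*(v))_i$ and $\iota(w)=\sum_iw_ie_i$. The operator $\Id-\iota\pi$ vanishes on $V$ and has norm at most $D+1$. Hence $\|(\Id-\iota\pi)A\|\leq(D+1)c=1/4$. The complex bounds follow from the choice of norm in Subsection~\ref{ss:holomorphic}.
\end{proof}

By compactness, there are $r_1,\la>0$ such that, for each $x\in X$, the map $T^q$ extends holomorphically to the complex ball of radius $r_1$ about $x$, with derivative bounded by $e^{\la q}$. If $p$ is a multiple of $q$ and $K_0=e^{\la p}$, then $g_x(z)=T^p(x+z)-T^p(x)$ extends to the complex ball $\|z\|<r_1/K_0$, with $\|Dg_x\|\leq K_0$. By the Schwarz lemma,
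\begin{equation}\label{eq:schwarz}
\|Dg_x(z)-Dg_x(0)\|\,\leq\,\frac{2K_0^2}{r_1}\,\|z\|\,\leq\,\frac1{4(D+1)}\qquad\text{if}\quad\|z\|<r:=\frac{r_1}{8(D+1)K_0^2}.
\end{equation}
For small $\ep$, set
$$p\,=\,q\Big\lfloor\frac{\log(1/\ep)}{3\la q}\Big\rfloor,\qquad K\,=\,1+2DK_0,\qquad\rho\,=\,\frac{r}{2D\ep}.$$
Both $K$ and $\rho$ are comparable to $\ep^{-1/3}$, so again $\kappa\to1$. We take $\ep$ so small that $\rho>4$ and Lemma~\ref{lem:modes}(b) applies to $p$.

\medskip

Fix $x\in X$ and $m\geq1$. Write $x_i=T^{ip}x$ and $G_i(z)=g_{x_i}(\ep z)/\ep$. For $1\leq i\leq m$, let $\pi_i,\iota_i$ be given by Lemma~\ref{lem:modes}(b) at the point $x_{i-1}$, and put $Q_i=\Id-\iota_i\pi_i$. On the complex ball $\|z\|<2D\rho=r/\ep$, the map $G_{i-1}$ fixes the origin and is $K_0$-Lipschitz. By \eqref{eq:schwarz}, the map $Q_iG_{i-1}$ is $\frac12$-Lipschitz there.

Given $a\in E$ with $\|a\|\leq1$ and $w=(w_1,\dots,w_m)\in\Delta^{mD}_\rho$, define recursively
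$$Z_0(a,w)\,=\,a,\qquad Z_i(a,w)\,=\,\iota_iw_i+Q_iG_{i-1}\big(Z_{i-1}(a,w)\big).$$
By induction $\|Z_i\|<2D\rho$, so these maps are well defined and holomorphic in $w$. A second induction gives
\begin{equation}\label{eq:recover}
\|Z_i(a,w)-Z_i(a',w')\|\,\leq\,\|a-a'\|+2D\,|w-w'|\qquad(0\leq i\leq m).
\end{equation}
The equations for the recorded coordinates are given by
$$F(a,w)\,=\,\Big(w_i-\pi_iG_{i-1}\big(Z_{i-1}(a,w)\big)\Big)_{1\leq i\leq m}.$$
Since $Z_{i-1}$ depends only on $a,w_1,\dots,w_{i-1}$, we have $\det D_wF\equiv1$. By \eqref{eq:recover},
\begin{equation}\label{eq:lipschitz}
|F(a,w)-F(a',w')|\,\leq\,K_0\,\|a-a'\|+K\,|w-w'|,
\end{equation}
and in particular $\|D_wF\|\leq K$.

For $y\in B_{mp+1}(x,\ep)$, put
$$z_i(y)\,=\,\frac{T^{ip}y-x_i}{\ep},\qquad w(y)\,=\,\big(\pi_iz_i(y)\big)_{1\leq i\leq m},\qquad F_y\,=\,F(z_0(y),\cdot).$$
Then $\|z_i(y)\|\leq1$ and $|w(y)|\leq1$. From $z_i(y)=G_{i-1}(z_{i-1}(y))$ and $\Id=\iota_i\pi_i+Q_i$ we deduce, by induction, that $Z_i(z_0(y),w(y))=z_i(y)$. Therefore $F_y(w(y))=0$, and (W1) holds. Condition (W2) follows from \eqref{eq:lipschitz} and condition (W3) from \eqref{eq:recover}, with a constant independent of $x$ and $m$.

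By Lemma~\ref{lem:modes}(a) we may apply Proposition~\ref{prop:words}, and we conclude that
$$\limsup_{\ep\to0^+}\ \log(1/\ep)\,h^*(T,\ep)\,\leq\,(6\log2)\,\la\,D\,<\,+\infty.$$
This proves Theorem~\ref{thm:banach}. \qed

\section{Open questions}\label{s:questions}

By Example~\ref{ex:quadratic}, the best universal constant in Theorem~\ref{thm:manifold} lies between $\frac12\log2$ and $4\log2$.

\begin{question}
What is its value? Can $R(T)\dim M$ be replaced by the largest sum of positive Lyapunov exponents of an invariant measure?
\end{question}

In Example~\ref{ex:quadratic} the tail entropy is produced by sets whose entropy is far below $h_{top}(T)$. So the example does not decide whether our estimate for the topological entropy at scale $\ep$ is optimal.

\begin{question}
Is there an analytic map with $\limsup_{\ep\to0^+}\log(1/\ep)\,\big(h_{top}(T)-h_\ep(T)\big)>0$?
\end{question}

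Our proof of Corollary~\ref{cor:mme} relies on analyticity through the Taylor estimate \eqref{eq:taylor}, whereas on compact manifolds its conclusion only requires $C^\infty$ regularity.

\begin{question}
Does Corollary~\ref{cor:mme} hold for $C^\infty$ maps of Banach spaces, under the same assumption on the derivative?
\end{question}

\end{document}
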